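\documentclass[11pt]{article}
\usepackage[letterpaper,margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,booktabs,enumitem}
\usepackage[hidelinks]{hyperref}
\setlist{topsep=0.2em,itemsep=0.1em}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\F}{\mathbb F}
\newcommand{\E}{\mathbb E}
\newcommand{\eps}{\varepsilon}
\newcommand{\tO}{\widetilde O}
\newcommand{\CR}{\mathsf{CR}}
\newcommand{\Host}{\mathsf{Host}}
\newcommand{\Soft}{\textnormal{\textsc{SoftSketch}}}
\newcommand{\Fold}{\textnormal{\textsc{FoldSketch}}}
\DeclareMathOperator{\Ber}{Ber}
\DeclareMathOperator{\Len}{Len}
\DeclareMathOperator{\supp}{supp}
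\DeclareMathOperator{\poly}{poly}
\DeclareMathOperator{\polylog}{polylog}

\title{Linear Set Reconciliation with $d^{1/2+o(1)}$ Additive Redundancy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A binary linear sketch for set reconciliation has to identify a vector of weight at most $d$ in $\F_2^n$, so it needs about $L(n,d):=\log\sum_{i\le d}\binom ni$ bits. Liu, Xu, Yang and Zhou recently came within $O(d)+\lambda\log^{O(1)}n$ bits of this bound at failure probability $2^{-\lambda}$, with polylogarithmic updates and $d\exp(O((\log\log n)^2))$ decoding time.

In the same public-coin model, we lower the redundancy to $\sqrt{\lambda d}\,d^{o(1)}\log^{O(1)}n$ and the worst-case decoding time to $d\log^{O(1)}n$. Updates remain polylogarithmic. For $n\le2^{\polylog d}$ and inverse-polynomial failure probability, the length is $L(n,d)+d^{1/2+o(1)}$. The result also gives codes for the binary symmetric channel with gap to capacity $n^{-1/2+o(1)}$, quasi-linear decoding, and parity-check matrices of polylogarithmic column weight.

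The construction folds the input into short columns whose posterior probabilities can be computed quickly, and compresses each column by polarization. The resulting map can have heavy columns. We make it sparse without adding any bits, by \emph{hosting} the intermediate values of one piece of the input in the sketch bits of the next piece.
\end{abstract}

\section{Introduction}

Two parties hold sets $A,B\subseteq[n]$ that differ in at most $d$ elements. \emph{Set reconciliation} asks them to find these elements from a short message, a task that arises whenever replicated data must be synchronized~\cite{MTZ03,EGUV11}. With an $\F_2$-linear sketch $\mathcal H$, the sum of the two parties' sketches is $\mathcal Hx$, where $x$ is the indicator vector of $A\triangle B$. The task is then to recover a vector of weight at most $d$ from $\mathcal Hx$. An insertion or deletion adds one column of $\mathcal H$ to the sketch, so fast updates require sparse columns.

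By counting, a sketch with failure probability at most $1/2$ has at least $L(n,d)-1$ bits, where
\[
L(n,d):=\log\sum_{i=0}^d\binom ni .
\]
The excess of the length over $L(n,d)$ is the \emph{redundancy}. Known sketches fall into three groups.

\textbf{1)} Algebraic sketches~\cite{MTZ03,DORS08} have redundancy $\Theta(d\log d)$. Peeling sketches~\cite{GM11,XZX26,KPW26} are faster, and the shortest of them has redundancy $\delta L(n,d)+O(d)$ for any constant $\delta>0$.

\textbf{2)} A uniformly random matrix has redundancy $\log(1/\eps)+O(1)$ at failure probability $\eps$, but it is not known how to decode it in polynomial time.

\textbf{3)} Liu, Xu, Yang and Zhou~\cite[Theorem~1.1]{LXYZ26} obtain redundancy $O(d)+\log(1/\eps)\log^{O(1)}n$, with $\log^{O(1)}n$ update time and $d\exp(O((\log\log n)^2))$ decoding time. This is the smallest redundancy we know of for a sketch with fast updates and decoding.

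The last bound still allows a constant number of wasted bits for every difference. We therefore ask:
\begin{quote}
\emph{Can the redundancy be polynomially smaller than $d$, when an update takes polylogarithmic time and decoding takes polylogarithmic time per difference?}
\end{quote}

\subsection{Our Results}

We show that roughly $\sqrt d$ redundant bits suffice, in the model of~\cite{LXYZ26}. Let $\lambda=\lceil\log(1/\eps)\rceil$, and let $\tO(\cdot)$ hide a fixed power of $\log n$. For a suitable absolute constant $c$, define the increasing function
\[
\psi(B):=(B+16)^{c/\log\log(B+16)}\qquad(B\ge0).
\]
Note that $\psi(B)=B^{o(1)}$ as $B\to\infty$.

\begin{theorem}[Main result]\label{thm:main}
Let $2\le d\le n$ and $0<\eps\le1/2$. There is a public-coin $\F_2$-linear sketch of length at most
\[
L(n,d)+\tO\bigl(\sqrt{\lambda d}\;\psi(d/\lambda)\bigr)
\]
from which every fixed $x\in\F_2^n$ of weight at most $d$ is recovered with probability at least $1-\eps$. Moreover:
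\begin{itemize}
\item \textbf{Updates:} every column has weight $\tO(1)$, and an update takes $\tO(1)$ time.
\item \textbf{Decoding:} the decoder takes $\tO(d)$ time in the worst case.
\end{itemize}
\end{theorem}

When $n\le2^{\polylog d}$ and $\lambda\le d^{1-\delta}$, the regime in which~\cite{LXYZ26} obtains $O(d)$, our redundancy is at most $d^{1-\delta/2+o(1)}$. Part (i) of the next corollary shows that our bound implies theirs for all parameters. Part (ii) removes the restriction on $n$.

\begin{corollary}[Sublinear redundancy]\label{cor:sub}
Fix constants $A,\alpha>0$ and $c_0\ge1$. Hidden constants and exponents below may depend on them.
\begin{enumerate}[label=(\roman*)]
\item The redundancy in Theorem~\ref{thm:main} is at most $d/\log^An+\tO(\lambda)$.
\item For $\eps=d^{-c_0}$ and every $n\ge d$, there is a sketch of length $L(n,d)+O(d^{1/2+\alpha})$ with $\tO(1)$ update time and $\tO(d)$ decoding time.
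\end{enumerate}
\end{corollary}

Taking $d$ proportional to $n$ gives a result on channel coding. Here $h$ is the binary entropy function.

\begin{corollary}[Sparse parity checks near capacity]\label{cor:bsc}
Fix $0<p<1/2$. For all integers $n\ge2$ and $\lambda\ge1$ there is a binary linear code of length $n$ and rate at least $1-h(p)-\tO(\sqrt{\lambda/n}\,\psi(n))$ with a parity-check matrix of column weight $\tO(1)$. On the binary symmetric channel with crossover probability $p$, it can be decoded in time $\tO(n)$ with block error probability at most $2^{-\lambda}$.
\end{corollary}

For $\lambda=n^\beta$ with $0<\beta<1$, no code improves the exponent of this gap to capacity; see~\cite[Proposition~2]{WD19b}. We do not prove a matching lower bound for Theorem~\ref{thm:main}. Our constants are very large, and the results are asymptotic. Table~\ref{tab} compares the bounds.

\begin{table}[ht]
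\centering
\begin{tabular}{lccc}
\toprule
\textbf{Scheme}&\textbf{Redundancy}&\textbf{Update}&\textbf{Decoding}\\
\midrule
Pinsketch~\cite{DORS08}&$\Theta(d\log d)$&$O(d)$&$\tO(d^2)$\\
Stuffed IBLTs~\cite{KPW26}&$\delta L(n,d)+O(d)$&$O_\delta(1)$&$O_\delta(d)$ expected\\
Random matrix&$O(\log d)$&$\tO(d)$&not known to be $\poly(d)$\\
Liu et al.~\cite{LXYZ26}&$O(d)$&$\polylog d$&$d\exp(O((\log\log d)^2))$\\
\textbf{Theorem~\ref{thm:main}}&$d^{1/2+o(1)}$&$\polylog d$&$d\polylog d$\\
\bottomrule
\end{tabular}
\caption{Bounds for $d^{1+\Omega(1)}\le n\le\poly(d)$ and $\eps=1/\poly(d)$.}
\label{tab}
\end{table}

\subsection{Technical Overview}

From~\cite{LXYZ26} we take the plan of encoding rows separately, recovering the resulting array one column at a time, and repairing the few remaining errors with an expander sketch. We change how columns are compressed, how rows are encoded, and how updates are kept local.

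\subsubsection{Soft predictions and polarization}

In~\cite{LXYZ26}, a row either guesses its next bit or abstains. Our rows report the conditional probability that the bit is $1$. By the chain rule, the conditional entropies of the columns add up to at most the entropy of the input. It is therefore enough to compress each column almost to its conditional entropy.

\Soft\ does this by polarization. It splits a column of length $m$ recursively, using small invertible matrices. A branch stops when its vector is nearly uniform or nearly predictable. Each leaf wastes $\tO(\Lambda)$ bits, where $\Lambda=\Theta(\lambda+\log n)$, and a potential argument gives about $\sqrt{m/\Lambda}$ leaves. The waste is thus about $\sqrt{\Lambda m}$.

\subsubsection{Computing the predictions in sublinear time}

The decoder cannot afford to look at all $n$ coordinates. \Fold\ repeatedly halves the input by adding adjacent coordinates, and the decoder reverses these steps. Suppose the current rows have length $R$. Each known one hides a uniform bit. Each known zero hides a cancelled pair of ones with probability $O(R^{-2})$.

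A row has about $R^t$ patterns of at most $t$ cancelled pairs, and the remaining patterns have probability about $R^{-t-1}$. So a single table of at most $m/\Lambda$ patterns explains all but $O(\Lambda)$ of the $m$ rows. With this table, a prediction takes $O(1)$ lookups on average.

\subsubsection{Hosting, and the unknown weight}

One input bit may reach a polynomial number of leaves, so the sketch described so far has slow updates. However, below the first $O(\log\log n)$ levels, the polarization trees form a circuit with fewer gates than the sketch has bits.

We split the input into pieces and decode them in order. Each gate $g=g'+g''$ of one piece borrows a sketch bit $z_g$ of the next piece. In place of $z_g$ we store $z_g+z_{g'}+z_{g''}$, and wherever the circuit would output $g$ we store $z_g$. A change now travels through only one layer of the circuit. The decoder can compute every offset $z_g+g$, which reveals the true outputs. Once it has decoded the piece, it knows every $g$ and gets the borrowed bits back.

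The chain of pieces solves a second problem as well. The predictions assume density about $d/n$, but the input may be much sparser. The decoder estimates the true density from the previous piece and adds random ones of its own to make up the difference. Piece sizes first grow and then shrink geometrically, so that neighbors are comparable and the two end pieces are small.

\subsection{Related Work}

\paragraph{Sketches for set reconciliation.}
The closest work is~\cite{LXYZ26}. Besides the plan described above, we follow its method of analyzing a run in which every recursive call is answered correctly. Stuffed IBLTs~\cite{KPW26} are longer than our sketch. In return they have constant update time, support multisets, and count the storage of their hash functions.

\paragraph{Polar coding.}
Polarization is due to Ar\i kan~\cite{Ari09,Ari10}, and Abbe~\cite{Abb10} applied it to sparse recovery and to sources of unknown bias. Large kernels give gap to capacity $n^{-1/2+\alpha}$ for any fixed $\alpha>0$. This was proved by Fazeli, Hassani, Mondelli and Vardy for erasures~\cite{FHMV21}, by Guruswami, Riazanov and Ye for binary-input symmetric channels~\cite{GRY20}, and by Wang and Duursma for all discrete memoryless channels~\cite{WD19b}. Thus the exponent $1/2$ for a fixed i.i.d.\ source is known. Those results decode in time $\tO(n)$ and do not give sparse parity checks.

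\Soft\ adapts this line of work. It chooses a random kernel for each node as in~\cite{GRY20,WD19b}, and bounds the two sides of the kernel by random coding and hashing arguments in the spirit of~\cite{WD19b}. It prunes the tree as in~\cite{WD19a} and protects leaves by outer codes, as in concatenated polar codes~\cite{MELK14}. We give a full proof because we need bounds that are uniform over sources, hold in finite precision, and control every level of the tree.

\paragraph{Sparse codes and auxiliary variables.}
Spatially coupled sparse codes achieve capacity~\cite{KRU13,Kas26}, but we know of no polynomial bound on the block length they need on the binary symmetric channel. Polar-based codes with sparse \emph{generator} matrices appear in~\cite{PMP23}. We are not aware of an earlier result combining the sparsity, rate and decoding time of Corollary~\ref{cor:bsc}.

Describing a dense code by a sparse graph with extra variables is standard; see, for example,~\cite{PSU05}. Hosting takes these variables from bits that must be stored anyway. It resembles the chaining of polar blocks~\cite{HU14} and the borrowing of full memory in catalytic computation~\cite{BCKLS14}.

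\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes the model, and Section~\ref{sec:con} defines the sketches. Section~\ref{sec:tools} states the probabilistic tools and proves the hosting lemma. Sections~\ref{sec:soft} and~\ref{sec:fold} analyze \Soft\ and \Fold. Section~\ref{sec:top} proves Theorem~\ref{thm:main} and its corollaries. Appendix~\ref{app} proves the probabilistic tools.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notations and conventions}

Logarithms are binary, and $H$ denotes Shannon entropy. We write $|x|$ for Hamming weight, $\Len(S)$ for the number of output bits of a linear map $S$, and $\Ber(p)^k$ for the law of $k$ independent bits of mean $p$. Long sparse vectors are represented by their supports.

As in~\cite{LXYZ26}, algorithms run on a word RAM with $\Theta(\log n)$-bit words. They have constant-time access to public random permutations, their inverses, and precomputed tables depending only on $(n,d,\lambda)$. These are not part of the sketch, and the time to prepare them is not counted. Our tables contain expanders, some rounded probabilities, and the trees of Section~\ref{sec:con-soft}. Remark~\ref{rem:find} explains how to find the trees in polynomial time.

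\subsection{Tools from prior work}

\begin{proposition}[Cheraghchi and Ribeiro~\cite{CR23}]\label{prop:cr}
Let $N,t\ge1$ and $t'=\min\{t,N\}$. There is a binary matrix $\CR_{N,t}$ with $N$ columns and $O(t'\log^2(N+2))$ rows such that the ones of any column can be listed in time $O(\log^2(N+2))$. A deterministic algorithm recovers every $x$ with $|x|\le t$ from $\CR_{N,t}x$ in time $O(t'\log^3(N+2))$.
\end{proposition}

We make this decoder return $0$ if it exceeds its time bound or finds a vector of weight above $t$. Its time and output weight are then bounded on every input.

\section{Construction}\label{sec:con}

\subsection{General framework}

Let $C_0\ge1$ be the absolute constant of Lemma~\ref{lem:kernel}, and let $\ell_0$ be the least power of two with $\ell_0\ge(4C_0)^4$. Throughout, $\Lambda$ is the least power of two with
\[
\Lambda\ge C(\lambda+\log n),
\]
where $C\ge2^{\ell_0}$ is an absolute constant fixed in Section~\ref{sec:top}. The letter $m$ always denotes a power of two with $\Lambda\le m\le2n$.

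\paragraph{Soft recovery problem.}
A \emph{source} $W=(X,Y)$ is a random bit $X$ together with finite-valued side information $Y$. Its \emph{posterior} is the random variable $\pi=\Pr[X=1\mid Y]$, and its entropy is $H(W)=H(X\mid Y)$. A \emph{forecast} is a multiple of $\xi:=m^{-9}$ in $[0,1]$.

\begin{problem}[Soft recovery]\label{prob:soft}
A \emph{sample} consists of $m$ independent copies $(X_r,Y_r)$ of a source $W$. Let $\bar\pi_r$ be the $r$th posterior rounded down to a multiple of $\xi$. An \emph{instance} for this sample is a vector $x\in\F_2^m$ with forecasts $f_1,\dots,f_m$ such that $(x_r,f_r)=(X_r,\bar\pi_r)$ for all but at most $7\Lambda$ indices $r$. The decoder must recover $x$ from its sketch and the forecasts.
\end{problem}

\paragraph{Programs.}
We describe how a linear map is computed as follows.

\begin{definition}
A \emph{program} for a linear map $S$ consists of binary matrices $\mathsf A,\mathsf B,\mathsf C,\mathsf D$, with $\mathsf B$ strictly lower triangular, such that
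\[
Sx=(\mathsf Cx,\ \mathsf Dg),\qquad\text{where } g=\mathsf Ax+\mathsf Bg.
\]
The entries of $g$ are the \emph{gates}, those of $\mathsf Cx$ the \emph{direct outputs}, and those of $\mathsf Dg$ the \emph{indirect outputs}. The \emph{size} is the number of gates plus the number of indirect outputs. The program is \emph{local} if the ones in any column of the four matrices can be listed in time $\tO(1)$.
\end{definition}

Forward substitution evaluates a local program in time $\tO(|x|+\text{size}+\Len(S))$. The map $S$ itself may still have heavy columns.

\paragraph{Hosting.}
Let $S_1,\dots,S_k$ be maps on separate inputs $x_1,\dots,x_k$, given by programs with $\gamma_1,\dots,\gamma_k$ gates. Call the sequence \emph{hostable} if $\gamma_k=0$ and each $S_{i+1}$ has at least $\gamma_i$ direct outputs. Put $\gamma_0=0$. Let $z_i$ be the first $\gamma_i$ entries of $\mathsf C_{i+1}x_{i+1}$, with $z_0$ and $z_k$ empty. The linear map $\Host(x_1,\dots,x_k)$ stores, for each $i$,
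\begin{equation}\label{eq:host}
a_i=\mathsf A_ix_i+(I+\mathsf B_i)z_i,\qquad
b_i=\mathsf D_iz_i,\qquad
c_i=\mathsf C_ix_i\text{ without its first $\gamma_{i-1}$ entries}.
\end{equation}

\subsection{The top-level construction}\label{sec:con-top}

If $d\ge n/2$, store $x$ itself. Otherwise, if $d\le\Lambda$, store $\CR_{n,d}x$. Now assume $\Lambda<d<n/2$.

\paragraph{Parameters.}
Let $N=2^w$ be the largest power of two not exceeding $n/d$. Put
\[
M=\lceil n/(\Lambda N)\rceil,\qquad n'=M\Lambda N,\qquad p=d/n'.
\]
Then
\begin{equation}\label{eq:par}
n\le n'<n+\Lambda n/d<2n,\qquad p<1/2,\qquad 1/4\le Np\le1,\qquad M\Lambda<4d.
\end{equation}
Write $M=B_1+\dots+B_k$ as a sum of $k=O(\log n)$ powers of two, such that $B_1=B_k=1$ and neighbors differ by a factor of at most $2$. To do so, take the largest $j$ with $3\cdot2^j-2\le M$, and start from $1,2,\dots,2^j,\dots,2,1$. The remainder is below $3\cdot2^j$, so it is a sum of at most two copies of $2^j$ and distinct smaller powers of two. Insert each of these next to an equal term. Put $m_i=B_i\Lambda$ and $n_i=m_iN$.

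\paragraph{Encoding.}
Pad the input with zeros to length $n'$, apply a public random permutation $\Pi$, and cut the result into \emph{pieces} $x_i\in\F_2^{n_i}$.

If $B_i=1$, let $S_i$ be $\CR_{n_i,3\Lambda}$, padded with zero outputs to length at least $m_i/2$. Its program has only direct outputs. If $B_i\ge2$, let $S_i$ be \Fold\ with parameters $(m_i,N,p)$, with the program from Theorem~\ref{thm:fold}(d). The sketch is $\Host(x_1,\dots,x_k)$. We check in Section~\ref{sec:top} that the sequence is hostable.

\paragraph{Decoding.}
For $i=1,\dots,k$, do the following, and finally undo $\Pi$.
\begin{enumerate}
\item Extract $S_ix_i$ from the sketch and the recovered piece $x_{i-1}$, by Lemma~\ref{lem:host}.
\item If $B_i=1$, recover $x_i$ by Proposition~\ref{prop:cr}.
\item If $B_i\ge2$, compute
\begin{equation}\label{eq:topup}
\widehat q=\min\Bigl\{p,\frac{|x_{i-1}|}{n_{i-1}}\Bigr\},\qquad
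\beta=\frac{p-\widehat q}{1-2\widehat q}\in[0,p].
\end{equation}
Let $\nu_i$ be the indicator of the first $\lfloor\beta n_i\rfloor$ values of an independent public random permutation of $[n_i]$. Run the \Fold\ decoder on $S_ix_i+S_i\nu_i$, and add $\nu_i$ to its output.
\end{enumerate}

\subsection{The \texorpdfstring{\Fold}{FoldSketch} construction}

The parameters are $m=B\Lambda$ with $B\ge2$, and $N=2^w$ and $p$ as in~\eqref{eq:par}. Put $K=\log B$. The sketch is designed for an input $x\sim\Ber(p)^{mN}$.

\paragraph{Folding.}
Set $x^{(w)}=x$. For $j=w-1,\dots,0$, define vectors of length $m2^j$ by
\[
x^{(j)}_a=x^{(j+1)}_{2a-1}+x^{(j+1)}_{2a},\qquad y^{(j)}_a=x^{(j+1)}_{2a}.
\]
The map $x^{(j+1)}\mapsto(x^{(j)},y^{(j)})$ is a bijection. The entries of $x^{(j)}$ are independent, with a common mean $p_j\le2^{w-j}p\le2^{-j}$.

\paragraph{Model rows.}
Fix a \emph{level} $j<w$, and put $R=2^j$. Cut $x^{(j)}$ and $y^{(j)}$ into $m$ consecutive rows $z_r,y_r\in\F_2^R$. Define
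\begin{equation}\label{eq:rho}
\rho=\frac{p_{j+1}^2}{p_{j+1}^2+(1-p_{j+1})^2}\le2p_{j+1}^2\le\frac1{2R^2},
\qquad t=\Bigl\lfloor\frac K{j+1}\Bigr\rfloor,
\end{equation}
and let $\tilde\rho$ be $\rho$ rounded down to a multiple of $1/(RB)$. A \emph{model row} is a pair $(z,\tilde y)$ with $\tilde y=u+\tilde e$, where:
\begin{itemize}
\item $z\sim\Ber(p_j)^R$, and $u$ is uniform among the vectors supported in $\supp(z)$;
\item $\tilde e$ is independent of $(z,u)$, with law $\Ber(\tilde\rho)^R$ conditioned on $|\tilde e|\le t$.
\end{itemize}
The row code is $Q=\CR_{R,K}$, which has $O(\log^3n)$ output bits. For each output position $s$, define the source
\[
W_{j,s}=\bigl((Q\tilde y)_s,\ (z,(Q\tilde y)_{<s})\bigr).
\]

\paragraph{Encoding.}
Store the following, padded with zero outputs to length at least $m/2$:
\begin{itemize}
\item the \Soft\ of the \emph{base column} $x^{(0)}$, for the source $\Ber(p_0)$ with no side information;
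\item for all $j$ and $s$, the \Soft\ of the \emph{column} $((Qy_r)_s)_{r\in[m]}$, for the source $W_{j,s}$;
\item for all $j$, the repair sketch $\CR_{mR,10\Lambda}\,y^{(j)}$.
\end{itemize}

\paragraph{Decoding.}
Recover $x^{(0)}$, using the rounded value of $p_0$ as every forecast. Then, for $j=0,\dots,w-1$:
\begin{enumerate}
\item Call row $r$ \emph{light} if $|z_r|\le K$. If $\sum_{r\text{ light}}2^{|z_r|}>6m$, stop and return $0$.
\item Recover the columns in order. For column $s$, the forecast of a light row is the posterior of $W_{j,s}$ at $z_r$ and the row's recovered prefix, rounded down. If this posterior is undefined or the row is not light, the forecast is $1/2$.
\item Decode each $Qy_r$ by Proposition~\ref{prop:cr}, obtaining an estimate $\widehat y$ of $y^{(j)}$.
\item Recover $y^{(j)}+\widehat y$ from the repair sketch by linearity, and form $x^{(j+1)}$.
\end{enumerate}

\subsection{The \texorpdfstring{\Soft}{SoftSketch} construction}\label{sec:con-soft}

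For a source $W$ with posterior $\pi$, put
\[
Z(W)=\E\,2\sqrt{\pi(1-\pi)},\qquad T(W)=\E|1-2\pi|,\qquad\theta(W)=\min\{Z(W),T(W)\}.
\]
The bit is nearly predictable when $Z$ is small, and nearly uniform when $T$ is small. Define the nondecreasing function
\[
\phi(0)=0,\qquad
\phi(\theta)=\Bigl(\frac{16}{\log(1/\theta)}\Bigr)^2\ \ (0<\theta\le2^{-16}),\qquad
\phi(\theta)=1\ \ (\theta\ge2^{-16}).
\]
A \emph{kernel} is an invertible $\ell\times\ell$ binary matrix $G$. Given $\ell$ independent copies $(\mathbf X,\mathbf Y)$ of $W$, put $U=G\mathbf X$ and $W^G_i=(U_i,(\mathbf Y,U_{<i}))$. The chain rule gives
\begin{equation}\label{eq:chain}
\sum_{i=1}^\ell H(W_i^G)=\ell H(W).
\end{equation}

\paragraph{The tree.}
Each node $v$ has a length $m_v$ and a source $W_v$, whose parameters we write as $H_v,Z_v,T_v,\theta_v$. The root has length $m$ and source $W$. An internal node with a kernel $G$ of size $\ell$ has $\ell$ children, of length $m_v/\ell$ and with sources $(W_v)^G_i$.

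The \emph{scale} of $v$ is $\tau_v=\log(m/m_v)$. Let $\ell(\tau)$ be the largest power of two not exceeding $\max\{\ell_0,\tau/4\}$. A tree is \emph{admissible} if each node is assigned one of the following types and meets its conditions.
\begin{enumerate}
\item \textbf{Sparse leaf:} $m_vZ_v\le2\Lambda$.
\item \textbf{Full leaf:} $m_vT_v\le2\Lambda$.
\item \textbf{Binary node:} $m_v\theta_v>\Lambda$ and $\theta_v\le2^{-16}$. The kernel is $(X_1,X_2)\mapsto(X_1+X_2,X_2)$.
\item \textbf{Wide node:} $m_v\theta_v>\Lambda$ and $\theta_v\ge2^{-17}$. The kernel has size $\ell=\ell(\tau_v)$, and the children $v'$ satisfy
\begin{equation}\label{eq:wide}
\sum_{v'}\phi(\theta_{v'})\le2C_0\sqrt\ell.
\end{equation}
\end{enumerate}
An internal node has $m_v>\Lambda\ge\ell(\tau_v)$, so its kernel size divides its length. Lemma~\ref{lem:kernel} supplies a kernel satisfying~\eqref{eq:wide}. Hence every node can be given a type, and an admissible tree exists. We fix one.

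\paragraph{Encoding.}
The root holds the input vector. An internal node cuts its vector into consecutive blocks of length $\ell$ and applies its kernel to each block. Child $i$ receives the $i$th output bit of every block. A full leaf stores its vector. A sparse leaf stores the image of its vector under $\CR_{m_v,11\Lambda}$.

\paragraph{Decoding.}
A call at $v$ receives $m_v$ forecasts and returns a vector.
\begin{itemize}
\item A full leaf returns its stored vector.
\item A sparse leaf guesses $1$ where the forecast exceeds $1/2$, and $0$ elsewhere. It adds the sketch of its guess to the stored sketch, decodes the difference, and corrects the guess.
\item An internal node calls its children in order. Before calling child $i$, it treats the forecasts of each block as the marginals of a product distribution. By enumerating $\F_2^\ell$, it computes the probability of $U_i=1$ given the recovered $U_{<i}$, using $1/2$ if this is undefined. This value, rounded down to a multiple of $\xi$, is the child's forecast. After the last child returns, the node applies $G^{-1}$ to each block.
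\end{itemize}

\section{Probabilistic tools and the decoding framework}\label{sec:tools}

\subsection{Concentration and polarization bounds}

The five lemmas of this subsection are proved in Appendix~\ref{app}.

\begin{lemma}[Upper tail]\label{lem:tail}
A sum of independent $[0,1]$-valued variables with total mean at most $\mu$ exceeds $\frac32\mu+\Lambda$ with probability at most $2^{-\Lambda}$.
\end{lemma}

\begin{lemma}[Change of measure]\label{lem:measure}
Let $\mathcal F\subseteq\F_2^k$.
\begin{enumerate}[label=(\alph*)]
\item A uniform vector of weight $a$ lies in $\mathcal F$ with probability at most $(k+1)\Ber(a/k)^k(\mathcal F)$.
\item For $0<p\le1/2$ and $0\le p'\le1$,
\[
\bigl(\Ber(p')^k(\mathcal F)\bigr)^2\le\Ber(p)^k(\mathcal F)\exp\bigl(2k(p'-p)^2/p\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{lemma}[Source parameters]\label{lem:source}
Let $W=(X,Y)$ be a source, and let $P_e=\E\min\{\pi,1-\pi\}$ be the least error probability in guessing $X$ from $Y$.
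\begin{enumerate}[label=(\alph*)]
\item $2P_e\le Z(W)\le2\sqrt{P_e}$ and $1-H(W)\le T(W)$.
\item If $f$ is a function of $Y$, then guessing $1$ exactly when $f>1/2$ errs with probability at most $P_e+2\E|f-\pi|$.
\item Under the kernel of a binary node, one child has $\theta\le2\theta(W)$ and the other has $\theta\le\theta(W)^2$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Random kernels]\label{lem:kernel}
There is an absolute constant $C_0\ge1$ such that, for every source $W$ and every $\ell\ge16$, a uniformly random kernel $G$ of size $\ell$ satisfies
\[
\E_G\sum_{i=1}^\ell\phi\bigl(\theta(W^G_i)+2^{-\ell}\bigr)\le C_0\sqrt\ell.
\]
\end{lemma}

\begin{lemma}[Stability of conditioning]\label{lem:stable}
Let $P$ and $\tilde P$ be product laws for $\mathbf X\in\F_2^\ell$, with marginals $\pi_j$ and $f_j$. Let $U=G\mathbf X$ for a kernel $G$. For each $i$,
\[
\E_{P}\bigl|P(U_i=1\mid U_{<i})-\tilde P(U_i=1\mid U_{<i})\bigr|\le2\sum_j|\pi_j-f_j|,
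\]
where an undefined conditional probability is read as $1/2$.
\end{lemma}

\subsection{From hosted bits to piece sketches}

\begin{lemma}[Hosting]\label{lem:host}
Let $S_1,\dots,S_k$ be a hostable sequence with local programs.
\begin{enumerate}[label=(\alph*)]
\item $\Len(\Host)=\sum_i\Len(S_i)$.
\item The ones of any column of $\Host$ can be listed in time $\tO(1)$.
\item From $\Host(x_1,\dots,x_k)$ and $x_{i-1}$, one can compute $S_ix_i$ in time $\tO(|x_{i-1}|+\gamma_{i-1}+\gamma_i+\Len(S_i))$. For $i=1$, no piece is needed.
\end{enumerate}
\end{lemma}

\begin{proof}
Index $i$ contributes $\Len(S_i)+\gamma_i-\gamma_{i-1}$ bits to~\eqref{eq:host}. The sum telescopes, and $\gamma_0=\gamma_k=0$. This proves (a).

Toggling a coordinate of $x_i$ adds one column of $\mathsf A_i$ to $a_i$ and changes $\tO(1)$ entries of $\mathsf C_ix_i$. Each such entry belongs to $c_i$ or to $z_{i-1}$. In the latter case it adds one column of $I+\mathsf B_{i-1}$ to $a_{i-1}$ and one column of $\mathsf D_{i-1}$ to $b_{i-1}$. Nothing else depends on $x_i$, which proves (b).

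For (c), let $g_i=(I+\mathsf B_i)^{-1}\mathsf A_ix_i$ be the vector of gate values. Forward substitution on the stored vector $a_i$ gives the offset
\[
\delta_i:=(I+\mathsf B_i)^{-1}a_i=g_i+z_i.
\]
The indirect outputs are $\mathsf D_ig_i=b_i+\mathsf D_i\delta_i$. The direct outputs are $(z_{i-1},c_i)$. For $i>1$ we have $z_{i-1}=\delta_{i-1}+g_{i-1}$, and $g_{i-1}$ is computed from $x_{i-1}$. Locality gives the time bound.
\end{proof}

\section{Performance of \texorpdfstring{\Soft}{SoftSketch}}\label{sec:soft}

\subsection{Performance guarantee and proof overview}

\begin{theorem}\label{thm:soft}
For every source $W$, \Soft\ has the following properties, with constants independent of $W$.
\begin{enumerate}[label=(\alph*)]
\item Its length is at most $mH(W)+\tO(\sqrt{\Lambda m}\,\psi(m/\Lambda))$.
\item Except with probability $m2^{-\Lambda}$ over the sample, it solves every instance of Problem~\ref{prob:soft} for that sample.
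\item The decoder takes $\tO(m)$ time on every input.
\item For $2\le P=\tO(1)$, it has a local program of size $O(mP^{-1/4}\log^4m)$.
\end{enumerate}
\end{theorem}

Parts (a), (c) and (d) come from counting the internal nodes at each scale. Part (b) requires showing that rounding barely affects the forecasts.

\subsection{Size of the tree}

\begin{lemma}\label{lem:tree}
Let $B=m/\Lambda$. In an admissible tree, the internal nodes of scale $\tau$ have total length at most $m2^{-\tau/4}\log^2m$. The tree has $\tO(\sqrt B\,\psi(B))$ nodes.
\end{lemma}

\begin{proof}
Let $\omega_v$ be the number of wide proper ancestors of $v$, and put
\[
\Phi(v)=\sqrt{m_v}\,\phi(\theta_v)\,(4C_0)^{-\omega_v}.
\]
We first show that the children of $v$ have total potential at most $\Phi(v)$.

At a binary node, $\log(1/\theta_v)\ge16$. By Lemma~\ref{lem:source}(c),
\[
\sum_{v'}\phi(\theta_{v'})\le\phi(2\theta_v)+\phi(\theta_v^2)
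\le\bigl((16/15)^2+1/4\bigr)\phi(\theta_v)\le\sqrt2\,\phi(\theta_v).
\]
The factor $\sqrt2$ cancels because the length halves. At a wide node, $\phi(\theta_v)\ge(16/17)^2>1/2$. So~\eqref{eq:wide} gives $\sum_{v'}\phi(\theta_{v'})\le4C_0\sqrt\ell\,\phi(\theta_v)$. This factor cancels because the length is divided by $\ell$ and $\omega$ increases by one.

The nodes of one scale form an antichain, so their total potential is at most that of the root, which is at most $\sqrt m$. An internal node has $\theta_v>1/m$, and hence $\phi(\theta_v)\ge1/\log^2m$. Let $\omega(\tau)$ be the largest $\omega_v$ among the internal nodes of scale $\tau$. The number of these nodes is then at most
\begin{equation}\label{eq:count}
2^{\tau/2}(4C_0)^{\omega(\tau)}\log^2m.
\end{equation}
Each wide ancestor adds at least $\log\ell_0\ge4\log(4C_0)$ to the scale, so $(4C_0)^{\omega(\tau)}\le2^{\tau/4}$. Multiplying~\eqref{eq:count} by the length $m2^{-\tau}$ proves the first claim.

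For the second, put $\kappa=\log(B+16)$. An internal node has scale below $\log B$. At most $\sqrt\kappa+1$ of its ancestors have scale below $\sqrt\kappa$. Every other wide ancestor has kernel size at least $\max\{\ell_0,\sqrt\kappa/8\}\ge\kappa^{1/4}$, so there are at most $4\kappa/\log\kappa$ of them. Thus
\[
(4C_0)^{\omega(\tau)}\le2^{c\kappa/\log\kappa}=\psi(B)
\]
for an absolute constant $c$. This fixes the constant in the definition of $\psi$. Summing~\eqref{eq:count} over $\tau<\log B$ gives $\tO(\sqrt B\,\psi(B))$ internal nodes, and each has $O(\log m)$ children.
\end{proof}

\subsection{Forecasts}

\begin{definition}[Guided run]
The \emph{guided run} on a vector and its forecasts is the run of the decoder in which the output of each call is replaced by the true vector of that node.
\end{definition}

In the guided run, entry $r$ of node $v$ and its forecast depend only on the root entries and forecasts in the $r$th consecutive interval of length $m/m_v$.

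\begin{lemma}\label{lem:forecast}
Consider the guided run on the sample $(X_r,\bar\pi_r)_{r\in[m]}$ itself. At each node $v$, the entries with their side information are independent copies of $W_v$. Each forecast $f$ is a function of the corresponding side information, and its posterior $\pi$ satisfies
\[
\E|f-\pi|\le\xi(m/m_v)^3\le m^{-6}.
\]
\end{lemma}

\begin{proof}
All claims hold at the root. Suppose they hold at an internal node, with error bound $\eta\ge\xi$. Different entries of child $i$ come from disjoint blocks, so they are independent copies of $(W_v)^G_i$. The child's forecast is a function of the block's forecasts and $U_{<i}$, and hence of $(\mathbf Y,U_{<i})$.

Given $\mathbf Y$, the block has a product law whose marginals are its posteriors. Apply Lemma~\ref{lem:stable} and average over $\mathbf Y$. Including rounding, the child's error is at most $2\ell\eta+\xi\le\ell^3\eta$, since $\ell\ge2$.
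\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:soft}]
\emph{Length.}
By Lemma~\ref{lem:source}(a), a full leaf stores $m_v\le m_vH_v+m_vT_v\le m_vH_v+2\Lambda$ bits. A sparse leaf stores $\tO(\Lambda)$ bits. By~\eqref{eq:chain}, the sum of $m_vH_v$ over all leaves is $mH(W)$. Lemma~\ref{lem:tree} now gives (a).

\emph{Recovery.}
Consider a sparse leaf in the guided run on the sample. By Lemmas~\ref{lem:forecast} and~\ref{lem:source}, its guesses err independently, and the expected number of errors is at most $m_v(Z_v/2+2m^{-6})\le2\Lambda$. By Lemma~\ref{lem:tail}, there are at most $4\Lambda$ errors, except with probability $2^{-\Lambda}$. Take a union bound over the at most $m$ leaves, and assume that no leaf exceeds this bound.

An instance differs from the sample at no more than $7\Lambda$ root positions. Each affects at most one position of each node. So in the guided run on the instance, every sparse leaf makes at most $11\Lambda$ errors. By induction on the order of the calls, the real run agrees with the guided run: each leaf receives the same forecasts, and its sketch corrects all its errors. This proves (b).

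\emph{Computation.}
The leaves have total length $m$ and take $\tO(m)$ time together. Forecasts have $O(\log m)$ bits and kernels have size $O(\log m)$, so an internal node can use exact rational arithmetic on numbers with $\tO(1)$ bits. At scale $\tau$ it takes time $\tO(m_v2^{\ell(\tau)})=\tO(m_v2^{\tau/4})$. By Lemma~\ref{lem:tree}, each of the $O(\log m)$ scales takes $\tO(m)$ time. This proves (c).

\emph{Program.}
Call an internal node \emph{deep} if $m_v\le m/P$. The gates are the entries of the deep nodes, with parents ordered before children. If a node has a deep parent, express its gates or stored bits in terms of the parent's gates. Express all other gates and stored bits directly in terms of the input.

By Lemma~\ref{lem:tree}, there are $O(mP^{-1/4}\log^2m)$ gates. A leaf stores $O(m_v\log^2m)$ bits, so the number of indirect outputs is at most $O(\log^2m)$ times the number of gates. This gives the size bound.

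A gate occurs in at most one entry of each child of its node, and so in $O(\log^3m)$ gates and outputs. For an input bit, note that there are at most $2^\tau$ nodes of scale $\tau$, so fewer than $2P$ internal nodes are not deep. The bit affects at most one entry in each of these nodes and their children. Walking down this part of the tree and applying Proposition~\ref{prop:cr} at sparse leaves lists its occurrences in time $\tO(P)$. This proves (d).
\end{proof}

\begin{remark}[Finding the tree]\label{rem:find}
Our theorems only need an admissible tree to exist. One can also be found with high probability in randomized polynomial time, from the root down. The functions $2\sqrt{\pi(1-\pi)}$ and $|1-2\pi|$ change by at most $2\sqrt\delta$ when $\pi$ changes by $\delta$. By Lemma~\ref{lem:forecast} and Hoeffding's inequality, $\poly(m)$ simulated guided runs therefore estimate $Z_v$ and $T_v$ within $1/(4m)$. This suffices to choose a valid type, because the conditions overlap.

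At a wide node, draw random kernels until the children's estimates, increased by $1/(4m)$, satisfy~\eqref{eq:wide}. An accepted kernel is valid. Since $2^\ell\le m$, Lemma~\ref{lem:kernel} and Markov's inequality show that at least half of all kernels are accepted when the estimates are accurate.
\end{remark}

\section{Performance of \texorpdfstring{\Fold}{FoldSketch}}\label{sec:fold}

\subsection{Performance guarantee and proof overview}

\begin{theorem}\label{thm:fold}
\Fold\ with parameters $(m,N,p)$ has the following properties.
\begin{enumerate}[label=(\alph*)]
\item Its length is at least $m/2$ and at most $mNh(p)+\tO(\sqrt{\Lambda m}\,\psi(m/\Lambda))$.
\item Its decoder is deterministic, and fails on $x\sim\Ber(p)^{mN}$ with probability at most $n^{O(1)}2^{-\Lambda}$.
\item The decoder takes $\tO(m)$ time on every input.
\item It has a local program of size at most $m/8$.
\end{enumerate}
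\end{theorem}

We show that model rows are close to true rows, that their posteriors are cheap to compute, and that heavy rows contribute little. The next three lemmas concern a fixed level $j$.

\subsection{Row predictions}

\begin{lemma}[Model rows]\label{lem:model}
A true row $(z,y)$ can be coupled with a model row $(z,\tilde y)$ so that
\[
\Pr[y\ne\tilde y\text{ or }|z|>K]\le4/B,\qquad H(\tilde y\mid z)\le H(y\mid z)+O(K/B).
\]
\end{lemma}

\begin{proof}
Given $z$, the entries of $y$ are independent. They are uniform on $\supp(z)$ and have mean $\rho$ elsewhere. We may therefore write $y=u+e$, where $e\sim\Ber(\rho)^R$ is independent of $(z,u)$.

Replacing $\rho$ by $\tilde\rho$ changes the law of $e$ by at most $1/B$ in total variation. By~\eqref{eq:rho}, the weight then exceeds $t$ with probability at most
\[
(R\rho)^{t+1}\le2^{-(j+1)(t+1)}\le1/B.
\]
So there is a coupling of $e$ and $\tilde e$, independent of $(z,u)$, with $\delta:=\Pr[e\ne\tilde e]\le2/B$. Also $\E2^{|z|}=(1+p_j)^R\le3$, so $\Pr[|z|>K]\le3/2^{K+1}\le2/B$. This proves the first bound.

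The number of possible values of $\tilde e$ is at most
\begin{equation}\label{eq:patterns}
(R+1)^t\le2^{(j+1)t}\le B.
\end{equation}
Given $z$, the vector $\tilde y$ thus takes at most $2^{|z|+K}$ values. Condition on whether $e=\tilde e$, an event independent of $z$. This gives
\[
H(\tilde y\mid z)-H(y\mid z)\le H(\tilde y\mid y,z)\le h(\delta)+\delta(\E|z|+K).
\]
Since $\E|z|\le1$ and $h(\delta)\le\delta\log(3/\delta)$, the right side is $O(K/B)$.
\end{proof}

\begin{lemma}[Computing posteriors]\label{lem:table}
After $\tO(B)$ preparation time for the level, any posterior of $W_{j,s}$ with $|z|\le K$ can be computed exactly in time $\tO(2^{|z|})$.
\end{lemma}

\begin{proof}
Enumerate the vectors $e$ of weight at most $t$. By~\eqref{eq:patterns}, there are at most $B$. Give each the mass $\tilde\rho^{|e|}(1-\tilde\rho)^{t-|e|}$, which is proportional to $\Pr[\tilde e=e]$. These masses have the common denominator $(RB)^t$, a number with $\tO(1)$ bits.

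Insert the strings $Qe$ into a binary trie, and record at each prefix $\sigma$ the total mass $\mu(\sigma)$ of the strings extending it. For $\sigma\in\F_2^s$,
\[
\Pr[(Q\tilde y)_{\le s}=\sigma\mid z]\ \propto\sum_{u:\ \supp(u)\subseteq\supp(z)}\mu\bigl(\sigma+(Qu)_{\le s}\bigr),
\]
with a factor that does not depend on $\sigma$. Evaluating this sum for both extensions of the given prefix yields the posterior, or shows that it is undefined.
\end{proof}

\begin{lemma}[Row weights]\label{lem:weights}
Each of the bounds
\[
\sum_{r:\,|z_r|\le K}2^{|z_r|}\le6m,\qquad\sum_{r:\,|y_r|>K}|y_r|\le5\Lambda
\]
fails with probability at most $2^{-\Lambda}$.
\end{lemma}

\begin{proof}
The rows are independent. After division by $B$, the contributions to the first sum lie in $[0,1]$ and have total mean at most $3m/B=3\Lambda$. Lemma~\ref{lem:tail} gives the first claim.

Let $V_r=|y_r|$ if $|y_r|>K$, and $V_r=0$ otherwise. Since $y_r\sim\Ber(p_{j+1})^R$ and $Rp_{j+1}\le1/2$, we have $\E4^{|y_r|}\le\exp(3/2)<5$. Hence
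\[
\E2^{V_r}\le1+2^{-K-1}\E4^{|y_r|}\le1+\frac5{2B},\qquad
\E2^{\sum_rV_r}\le\exp(5\Lambda/2)\le2^{4\Lambda}.
\]
Markov's inequality gives the second claim.
\end{proof}

\subsection{Completing the proof}

\begin{proof}[Proof of Theorem~\ref{thm:fold}]
There are $w=O(\log n)$ levels and $O(\log^4n)$ columns in all.

\emph{Length.}
At level $j$, the chain rule and Lemma~\ref{lem:model} give
\[
m\sum_sH(W_{j,s})=mH(Q\tilde y\mid z)\le mH(\tilde y\mid z)\le H(y^{(j)}\mid x^{(j)})+O(K\Lambda).
\]
Since folding is bijective,
\[
H(x^{(0)})+\sum_{j<w}H(y^{(j)}\mid x^{(j)})=H(x)=mNh(p).
\]
Apply Theorem~\ref{thm:soft}(a) to each column, and add $\tO(\Lambda)$ bits for the repair sketches. Padding preserves the bound because $mNh(p)\ge2mNp\ge m/2$.

\emph{Recovery.}
The base column is covered by Theorem~\ref{thm:soft}(b). It remains to bound the probability that level $j$ fails when it is given the true $x^{(j)}$.

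Couple the rows independently by Lemma~\ref{lem:model}. Call a row \emph{exceptional} if $y_r\ne\tilde y_r$ or $|z_r|>K$. The expected number of exceptional rows is at most $4\Lambda$. By Lemma~\ref{lem:tail}, there are at most $7\Lambda$, except with probability $2^{-\Lambda}$. For each $s$, the model rows form a sample of $W_{j,s}$.

Assume that there are at most $7\Lambda$ exceptional rows, that each of these samples satisfies the conclusion of Theorem~\ref{thm:soft}(b), and that both bounds of Lemma~\ref{lem:weights} hold. Then step~1 does not stop. If the columns before $s$ are correct, column $s$ and its forecasts agree with the sample outside the exceptional rows. They form an instance of Problem~\ref{prob:soft}, so column $s$ is correct too.

Step~3 therefore recovers every row with $|y_r|\le K$. Any other row contributes at most $|y_r|+K\le2|y_r|$ errors. Thus $|y^{(j)}+\widehat y|\le10\Lambda$, and step~4 succeeds. A union bound over all levels and columns gives failure probability $O(m\log^4n)2^{-\Lambda}$.

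\emph{Computation.}
By the test in step~1 and Lemma~\ref{lem:table}, the forecasts for a column take $\tO(m)$ time. So does the call to \Soft. On every input, the computed $y^{(j)}$ has weight at most $mK+10\Lambda$, and $|x^{(j+1)}|\le|x^{(j)}|+2|y^{(j)}|$. All computed vectors thus have weight $\tO(m)$, and steps~1, 3 and~4 take $\tO(m)$ time.

\emph{Program.}
Use Theorem~\ref{thm:soft}(d) for every column, with $P$ a large enough constant multiple of $\log^{32}n$. The total size is $O(mP^{-1/4}\log^8n)\le m/8$. The repair sketches and the padding are direct outputs. An input bit affects one entry of $x^{(0)}$ and at most one entry of each $y^{(j)}$, hence at most one entry of each column. These entries can be found in $\tO(1)$ time. So the program remains local when the columns are expressed in terms of $x$.
\end{proof}

\section{Top-level analysis and the main theorem}\label{sec:top}

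\subsection{Proof overview}

A permuted fixed input can be compared with independent bits of some unknown mean $q\le p$. We first show that the added vector $\nu_i$ brings this mean close enough to $p$ for Theorem~\ref{thm:fold} to apply. The main theorem then follows by summing over the pieces and using Lemma~\ref{lem:host}.

\subsection{Adapting to the unknown weight}

\begin{lemma}\label{lem:topup}
Suppose $(x_1,\dots,x_k)\sim\Ber(q)^{n'}$ with $0\le q\le p$. When given the true $x_{i-1}$, iteration $i$ of the top-level decoder fails with probability at most $n^{O(1)}2^{-\Lambda/300}$.
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:host}, the iteration obtains $S_ix_i$. Every piece has $\E|x_i|\le pn_i\le m_i$. If $B_i=1$, Lemma~\ref{lem:tail} gives $|x_i|\le3\Lambda$ except with probability $2^{-\Lambda}$.

Now let $B_i\ge2$, so that $i\ge2$. Put $\Delta=\sqrt{\Lambda m_{i-1}}/10\le m_{i-1}$. By Bernstein's inequality, $|x_{i-1}|$ differs from $qn_{i-1}$ by more than $\Delta$ with probability at most
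\[
2\exp\Bigl(-\frac{\Delta^2}{2m_{i-1}+2\Delta/3}\Bigr)\le2\exp(-\Lambda/300).
\]
Fix an $x_{i-1}$ for which this does not happen. This fixes $\widehat q$ and $\beta$, and leaves the law of $x_i$ unchanged. Since $q\le p$ and $m_i\le2m_{i-1}$,
\[
n_i|\widehat q-q|\le\frac{m_i}{m_{i-1}}\Delta\le\frac{\sqrt{2\Lambda m_i}}{10}.
\]

Put $\beta'=\lfloor\beta n_i\rfloor/n_i$. By Lemma~\ref{lem:measure}(a), we may replace $\nu_i$ by an independent vector with law $\Ber(\beta')^{n_i}$, losing a factor $n_i+1$. Then $x_i+\nu_i\sim\Ber(p')^{n_i}$, where $p'=q+\beta'-2q\beta'$. By~\eqref{eq:topup}, $p=\widehat q+\beta-2\widehat q\beta$. The function $a+b-2ab$ is $1$-Lipschitz in each variable on $[0,1]^2$, so
\[
n_i|p'-p|\le n_i|\widehat q-q|+1\le\sqrt{\Lambda m_i}/5.
\]
As $pn_i\ge m_i/4$, this gives $\exp(2n_i(p'-p)^2/p)\le\exp(8\Lambda/25)\le2^{\Lambda/2}$.

Let $\mathcal F$ be the fixed set of vectors on which the \Fold\ decoder fails. Theorem~\ref{thm:fold}(b) and Lemma~\ref{lem:measure}(b) yield
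\[
\Ber(p')^{n_i}(\mathcal F)\le\bigl(n^{O(1)}2^{-\Lambda}\cdot2^{\Lambda/2}\bigr)^{1/2}=n^{O(1)}2^{-\Lambda/4}.\qedhere
\]
\end{proof}

\subsection{The main theorem}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $d\ge n/2$, the length is $n\le L(n,d)+1$. If $d\le\Lambda$, it is $\tO(d)\le\tO(\sqrt{\Lambda d})=\tO(\sqrt{\lambda d})$. Both cases are error-free and meet the time bounds. Assume $\Lambda<d<n/2$.

\emph{Hosting and updates.}
Each $S_i$ has at least $m_i/2$ outputs and a local program of size at most $m_i/8$. So $S_{i+1}$ has at least $3m_{i+1}/8$ direct outputs, while $\gamma_i\le m_i/8\le m_{i+1}/4$. Also $\gamma_k=0$, since $B_k=1$. The sequence is therefore hostable. Lemma~\ref{lem:host}(b) bounds the column weight and the update time.

\emph{Length.}
By~\eqref{eq:par}, $m_i<4d$ and $B_i<4d/\Lambda\le d/\lambda$. Also $\Lambda=\tO(\lambda)$ and $k=O(\log n)$. Lemma~\ref{lem:host}(a), Theorem~\ref{thm:fold}(a) and Proposition~\ref{prop:cr} bound the length by
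\[
\sum_{i=1}^k\Bigl(n_ih(p)+\tO\bigl(\sqrt{\Lambda m_i}\,\psi(B_i)\bigr)\Bigr)
\le n'h(d/n')+\tO\bigl(\sqrt{\lambda d}\,\psi(d/\lambda)\bigr).
\]
For $a\ge n$, the derivative of $a\,h(d/a)$ is $-\log(1-d/a)\le2d/n$. Using $n'-n<\Lambda n/d$ and the standard bound $\binom nd\ge2^{nh(d/n)}/(n+1)$, we get
\[
n'h(d/n')\le nh(d/n)+2\Lambda\le L(n,d)+\log(n+1)+2\Lambda.
\]
Since $\Lambda\le\sqrt{\Lambda d}$, the length is as claimed.

\emph{Recovery.}
The permuted input is uniform among the vectors of weight $|x|$. Put $q=|x|/n'\le p$. By Lemma~\ref{lem:measure}(a), we may replace it by $\Ber(q)^{n'}$, losing a factor $n'+1$. If decoding fails, the first failing iteration was given the correct previous piece. Lemma~\ref{lem:topup} and a union bound give total failure probability $n^{O(1)}2^{-\Lambda/300}$. The exponent of $n$ does not depend on $C$. For a large enough absolute constant $C$, the probability is at most $2^{-\lambda}\le\eps$.

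\emph{Decoding time.}
We have $\Len(S_i)=\tO(m_i)$, because $Nh(p)=O(\log n)$ and $\psi(B_i)=O(\sqrt{B_i})$. Moreover $|\nu_i|\le m_i$, and the vector returned for piece $i$ always has weight $\tO(m_i)$. By Lemma~\ref{lem:host}(c) and Theorem~\ref{thm:fold}(c), iteration $i$ takes $\tO(m_i)$ time whether or not it succeeds. Finally, $\sum_im_i<4d$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:sub}]
(i) If $\lambda>d$, the redundancy is $\tO(\lambda)$. Otherwise $\psi(d/\lambda)=O((d/\lambda)^{1/4})$, so for some $\Gamma=\tO(1)$ the redundancy is at most
\[
\Gamma d^{3/4}\lambda^{1/4}=\Bigl(\frac d{\log^An}\Bigr)^{3/4}\bigl(\lambda\Gamma^4\log^{3A}n\bigr)^{1/4}
\le\frac d{\log^An}+\lambda\Gamma^4\log^{3A}n.
\]

(ii) Let $C_1$ be the exponent of $\log n$ in the length bound of Theorem~\ref{thm:main}, and put $M_0=3\lceil d^{c_0+2}\rceil$. If $\log n\le d^{\alpha/(2C_1)}$ or $n<8M_0^2$, that theorem already gives the claim. Otherwise $d=\tO(1)$, and we shrink the universe as follows.

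Let $N=2^w$ be the largest power of two not exceeding $n/M_0$, and let $M=\lceil n/N\rceil$. Then $M_0\le M\le2M_0<N$. Pad the input to length $MN$, and identify its coordinates with $[M]\times\F_N$ by a public random bijection. The nonzero coordinates lie in distinct rows, except with probability $\binom d2/M\le\eps/2$.

Sketch the vector of row parities by Theorem~\ref{thm:main}, with universe $M$ and failure probability $\eps/2$. This takes $L(M,d)+d^{1/2+o(1)}$ bits. Let $a_r\in\F_N$ be the sum of the positions of the ones in row $r$, and fix distinct $\zeta_1,\dots,\zeta_M\in\F_N$. Also store $\sum_r\zeta_r^{\,j}a_r$ for $0\le j<d$, using $dw$ bits. The parities identify the occupied rows, and a Vandermonde system then gives their positions. All maps are $\F_2$-linear, and updates and decoding take $\poly(d,\log n)=\tO(1)$ time.

Since $M\ge3d$, we have $L(M,d)\le\log\binom Md+1$. Moreover
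\[
\binom MdN^d\le\binom{MN}d\le\binom nd\Bigl(1+\frac N{n-d}\Bigr)^d\le\binom nd\exp(2d/M_0)\le2\binom nd.
\]
Hence $L(M,d)+dw\le L(n,d)+2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:bsc}]
Let $d=\lceil pn+\sqrt{\lambda n}\rceil$. If $d>n/2$, then $\sqrt{\lambda/n}$ is bounded below in terms of $p$, and the zero code suffices. Otherwise apply Theorem~\ref{thm:main} with $\eps=2^{-\lambda-1}$.

By Hoeffding's inequality, the channel noise has weight above $d$ with probability at most $\exp(-2\lambda)\le2^{-\lambda-1}$. By averaging, some fixed choice of the public coins recovers the noise with probability at least $1-2^{-\lambda}$. Take the resulting matrix as the parity-check matrix. The syndrome of the received word is the sketch of the noise, and it can be computed and decoded in time $\tO(n)$. The rate bound follows from $L(n,d)\le nh(d/n)\le nh(p)+h'(p)(d-pn)$.
\end{proof}

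\section{AI disclosure}

The construction, the proofs and the text of this paper were produced by an AI system, Anthropic's Claude. The arguments use no experiments or machine verification.

\appendix
\section{Proofs of the probabilistic tools}\label{app}

\paragraph{Upper tail (Lemma~\ref{lem:tail}).}
For $V\in[0,1]$ we have $2^V\le1+V$. Hence $\E2^{\sum_rV_r}\le\exp(\mu)\le2^{3\mu/2}$, and Markov's inequality applies.\qed

\paragraph{Change of measure (Lemma~\ref{lem:measure}).}
Under $\Ber(a/k)^k$, the weight $a$ is a most likely one among $k+1$ values. Conditioned on this weight, the vector is uniform. This proves (a).

For (b), the likelihood ratio of $\Ber(p')^k$ to $\Ber(p)^k$ has second moment
\[
\Bigl(1+\frac{(p'-p)^2}{p(1-p)}\Bigr)^k\le\exp\bigl(2k(p'-p)^2/p\bigr)
\]
under $\Ber(p)^k$. Apply the Cauchy--Schwarz inequality.\qed

\paragraph{Source parameters (Lemma~\ref{lem:source}).}
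Put $\delta=\min\{\pi,1-\pi\}$. Then $\delta\le\sqrt{\pi(1-\pi)}\le\sqrt\delta$ and $h(\pi)\ge2\delta=1-|1-2\pi|$. Taking expectations and using Jensen's inequality gives (a).

If the guesses based on $f$ and on $\pi$ differ, then $1/2$ lies between $f$ and $\pi$. The additional conditional error is then $|1-2\pi|\le2|f-\pi|$. This gives (b).

For (c), let $a,b$ be the independent posteriors of the two copies, and write $\bar a=1-a$ and $\bar b=1-b$. The posterior $\pi_1$ of $U_1$ satisfies $1-2\pi_1=(1-2a)(1-2b)$. Hence $T_1=T^2$. It also follows that $\pi_1(1-\pi_1)\le a\bar a+b\bar b$, so $Z_1\le2Z$. Given the side information, $(U_1,U_2)$ equals $00,01,10,11$ with probabilities $\bar a\bar b,\ ab,\ a\bar b,\ \bar ab$. Therefore
\[
Z_2=\E\,4\sqrt{a\bar ab\bar b}=Z^2,\qquad
T_2=\E\bigl(|1-a-b|+|a-b|\bigr)=\E\max\{|1-2a|,|1-2b|\}\le2T.
\]
Use the two bounds on $Z$ if $\theta=Z$, and the two bounds on $T$ otherwise.\qed

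\paragraph{Random kernels (Lemma~\ref{lem:kernel}).}
All constants in this proof are absolute. Write $H=H(W)$, let $P(\cdot\mid\mathbf Y)$ be the conditional law of $\mathbf X$, and put $J=-\log P(\mathbf X\mid\mathbf Y)$. Then $J$ is a sum of $\ell$ independent variables $J_j\ge0$, each with mean $H\le1$ and with $\E2^{J_j}\le2$.

We have $\exp(a)\le1+a+a^2\exp(|a|)$ for real $a$, and $(a+1)^2\exp((a+1)/4)=O(2^a)$ for $a\ge0$. It follows that $\E\exp(s(J_j-H))\le1+O(s^2)$ for $|s|\le1/4$. Taking $s=\pm\ell^{-1/2}$ and applying Markov's inequality gives
\begin{equation}\label{eq:info}
\Pr\bigl[|J-\ell H|\ge a\sqrt\ell\,\bigr]=O(2^{-a})\qquad(a\ge0).
\end{equation}
Let $G_i$ consist of the first $i$ rows of $G$. For $x\ne0$, the vector $Gx$ is uniform among the nonzero vectors, so
\begin{equation}\label{eq:univ}
\Pr_G[G_ix=0]\le2^{-i}.
\end{equation}
Fix $i$, and put $D=|i-\ell H|/\sqrt\ell$ and $\gamma=(i+\ell H)/2$. We claim that $\E_G\theta(W_i^G)=O(2^{-D/4})$.

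\emph{Case $i\ge\ell H$.}
At most $2^\gamma$ vectors $x$ have $P(x\mid\mathbf Y)\ge2^{-\gamma}$. Guess $U_i$ using any such $x$ with $G_{i-1}x=U_{<i}$. The guess can fail only if $J>\gamma$ or a wrong vector matches. By~\eqref{eq:info} and~\eqref{eq:univ}, this has probability at most
\[
O(2^{-D/2})+2^{\gamma-i+1}=O(2^{-D/2}).
\]
Lemma~\ref{lem:source}(a) and Jensen's inequality give $\E_GZ(W_i^G)=O(2^{-D/4})$.

\emph{Case $i<\ell H$.}
We use the argument of the leftover hash lemma~\cite{ILL89}. For fixed $\mathbf Y$, write $P(\cdot\mid\mathbf Y)=\mu+\mu'$, where $\mu$ is the restriction to the vectors of probability at most $2^{-\gamma}$. By~\eqref{eq:info}, $\E\|\mu'\|_1=\Pr[J<\gamma]=O(2^{-D/2})$.

Let $G_i\mu$ be the image measure on $\F_2^i$, and let $\bar\mu$ be the constant function $2^{-i}\|\mu\|_1$. Expanding the square and using~\eqref{eq:univ},
\[
\E_G\|G_i\mu-\bar\mu\|_2^2=\E_G\|G_i\mu\|_2^2-2^{-i}\|\mu\|_1^2\le\|\mu\|_2^2\le2^{-\gamma}.
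\]
By Cauchy--Schwarz, $\E_G\|G_i\mu-\bar\mu\|_1\le2^{(i-\gamma)/2}\le2^{-D/4}$. The triangle inequality gives
\begin{align*}
T(W_i^G)&=\E_{\mathbf Y}\sum_{\sigma\in\F_2^{i-1}}\bigl|\Pr[U_{\le i}=\sigma0\mid\mathbf Y]-\Pr[U_{\le i}=\sigma1\mid\mathbf Y]\bigr|\\
&\le\E_{\mathbf Y}\bigl(\|G_i\mu-\bar\mu\|_1+\|\mu'\|_1\bigr).
\end{align*}
So $\E_GT(W_i^G)=O(2^{-D/4})$, and the claim follows.

Since $D\le\sqrt\ell$, the variable $\theta(W_i^G)+2^{-\ell}$ also has mean $O(2^{-D/4})$. It exceeds $2^{-D/8}$ with probability $O(2^{-D/8})$. As $\phi$ is nondecreasing and at most $1$,
\[
\E_G\,\phi\bigl(\theta(W_i^G)+2^{-\ell}\bigr)\le O(2^{-D/8})+\phi(2^{-D/8})=O\bigl((1+D)^{-2}\bigr).
\]
Each unit interval of values of $D$ accounts for $O(\sqrt\ell)$ indices $i$. The sum over $i$ is therefore $O(\sqrt\ell)$.\qed

\paragraph{Stability of conditioning (Lemma~\ref{lem:stable}).}
For $\sigma\in\F_2^{i-1}$, write $P(\sigma)$ for the probability of $U_{<i}=\sigma$. Define $P(\sigma b)$ and $P(b\mid\sigma)$ accordingly, and likewise for $\tilde P$. The identity $\tilde P(\sigma1)\tilde P(0\mid\sigma)=\tilde P(\sigma0)\tilde P(1\mid\sigma)$ holds even when $\tilde P(\sigma)=0$. Thus
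\begin{align*}
P(\sigma)\bigl|P(1\mid\sigma)-\tilde P(1\mid\sigma)\bigr|
&=\bigl|P(\sigma1)\tilde P(0\mid\sigma)-P(\sigma0)\tilde P(1\mid\sigma)\bigr|\\
&\le|P(\sigma1)-\tilde P(\sigma1)|+|P(\sigma0)-\tilde P(\sigma0)|.
\end{align*}
The sum over $\sigma$ is at most $\|P-\tilde P\|_1$. Changing the marginals one at a time bounds this by $2\sum_j|\pi_j-f_j|$.\qed

\end{document}
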